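\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\makeatletter
\def\subsubsection{\@startsection{subsubsection}{3}%
  \z@{.5\linespacing\@plus.7\linespacing}{-.5em}{\normalfont\bfseries}}
\makeatother
\def\a{\alpha}
\def\d{\delta}
\def\om{\omega}
\def\Om{\Omega}
\def\M{\overline{M}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\L{\mathcal{L}}
\def\R{\mathcal{R}}
\def\End{\mathrm{End}}
\def\Ind{\mathrm{Ind}}
\def\disc{\mathrm{disc}}
\def\cyl{\mathrm{cyl}}
\def\Pf{\smallskip\noindent{\bf Proof.} }

\begin{document}

\title[Discrete torsion in all genera]{Discrete torsion and the classification of $G$--equivariant cohomological field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any finite group $G$ we classify the $G$--equivariant cohomological field
theories whose twisted sectors are locally generated by units. Such a theory
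is determined by its untwisted sector, by discrete torsion and by a unique
$R$--matrix on the twisted sectors, and every choice of discrete torsion
occurs. Semisimplicity is not assumed. We deduce the Givental--Teleman
classification for semisimple $G$--equivariant theories. We also show that if
$G$ lies in a connected linear algebraic group acting on a smooth projective
variety $X$, then the Gromov--Witten theory of $[X/G]$ is obtained in all genera
from that of $X$ by tensor products with twisted group rings and
$R$--matrices.
\end{abstract}
\maketitle

\section*{Introduction}

To orbifold a two--dimensional field theory by a finite group $G$ one adjoins
to it a twisted sector for each element of $G$. As Vafa [V] observed, the
result can always be modified by a class in $H^2(G,k^*)$, called discrete
torsion. For $G$--Frobenius algebras Kaufmann [K] identified this modification
with the tensor product by a twisted group ring $k^{\a}[G]$ and proved that
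there are no other universal rescalings. He also singled out the algebras that
are Galois over their identity sector. The semisimple $G$--Frobenius algebras
were classified in terms of such classes by Turaev [Tu], see also [MS].

A $G$--Frobenius algebra is only the degree zero part of what geometry provides.
The whole structure is a $G$--equivariant cohomological field theory
($G$--CohFT) in the sense of Jarvis, Kaufmann and Kimura [JKK], that is, a system
of cohomology classes on the moduli spaces of admissible $G$--covers. Petersen [P]
proved that the Gromov--Witten theory of a global quotient is of this kind. One
would like to know whether discrete torsion is still the only ambiguity of
orbifolding at this level. There is room for many others, since already in genus
zero these moduli spaces have much cohomology that does not come from the moduli
of curves. For trivial $G$ one has the classification of Givental and Teleman
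[G2, Te], which requires semisimplicity. For non--trivial $G$ the closest general
results known to us concern groups that act trivially [JK] and, more generally,
banded gerbes [TT].

We answer the question for \emph{locally Galois} theories. These are the ones in
which, for each primitive idempotent $p$ of the untwisted sector and each $g$ in
its stabilizer $G_p$, the sector $pA_g$ contains a unit of $pA$. Our main result,
Theorem \ref{main}, says that every such theory has the form
$$
\Om=R.\bigoplus_{p\ \mathrm{mod}\ G}\Ind_{G_p}^G
\bigl(\Lambda_p\otimes k^{\a_p}[G_p]\bigr),\qquad \a_p\in H^2(G_p,k^*),
$$
where the $\Lambda_p$ are ordinary CohFTs and $R$ is an element of Givental's
group. Once the untwisted theory is fixed, all $\a_p$ occur, and the only further
freedom is a unique $R$--matrix on the twisted sectors, which is determined in
genus zero. The $\Lambda_p$ need not be semisimple and may have odd classes.

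The hypothesis holds in two basic situations. It holds whenever the untwisted
sector is semisimple, and this gives the Givental--Teleman classification for all
finite groups. It also holds for the Gromov--Witten theory of $[X/G]$ whenever $G$
acts on $X$ through a connected linear algebraic group, with no condition on
the smooth projective variety $X$. In this case the theory of the orbifold is
determined in all genera by the theory of $X$ and by equivariant genus zero
invariants. We do not give a closed formula for $R$.

Teleman's proof stabilizes the genus, and this is where it needs semisimplicity.
We keep the genus fixed and add branch points, at which the units are inserted.
If branch points may collide, then the branched $G$--covers of a surface form a
rationally acyclic space. This is a relative of the contractibility theorems for
the Ran space [BD] and for spaces of rational maps [Ga], and of nonabelian
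Poincar\'e duality [L]. Spaces of this type were studied by Bianchi [B]. Deligne's
theory of weights [D] turns acyclicity into a descent statement on the compact
moduli spaces. The $R$--matrix then comes out of localization on graph spaces, a
technique due to Givental [G1]. Our proof of its uniqueness rests on the link
between $R$--matrices and differential operators found in [DSV]. The units in
Gromov--Witten theory are fractional versions of Seidel's elements [S]; see [TW]
for Seidel elements of orbifolds and [MSS] for the Floer theory of global quotients.

The first section fixes the definitions and states the main theorem. The second
treats the space of branched covers. In the third we compute the first order
deformations of a theory that is pulled back from a quotient group. The fourth
section proves the classification, and the fifth contains the two applications.

\section{$G$--Frobenius algebras and $G$--CohFTs}

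Throughout, $G$ is a finite group with unit $e$, and $k$ is an algebraically
closed field of characteristic zero. Varieties are complex and cohomology has
coefficients in $k$. Vector spaces are $\mathbb Z/2$--graded, and Koszul signs
are understood.

A $G$--Frobenius algebra is one in the sense of [K] with trivial character. Thus
$A=\bigoplus_gA_g$ is a finite dimensional $G$--graded algebra with an invariant
non--degenerate metric $\eta$ and a compatible $G$--action $\varphi$. One has
$\varphi_g|_{A_g}=\mathrm{id}$ and $ab=\varphi_g(b)a$ for $a\in A_g$, and the
super--trace axiom holds. We write $r^*$ for the $\eta$--adjoint of an operator.

\subsection{Definition}
Let $\M^G_{\gamma,n}$ be the stack of admissible $G$--covers $P\to C$ of stable
$n$--pointed curves of genus $\gamma$, with a chosen point $\tilde x_i\in P$ over
each marked point. It is smooth and proper, and it is flat and quasi--finite over
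$\M_{\gamma,n}$ [JKK]. A \emph{$G$--CohFT} on $A$ is an even multilinear system of
classes $\Om(v_1,\dots,v_n)$, $v_i\in A_{g_i}$, on the parts of the
$\M^G_{\gamma,n}$ where the monodromy at $\tilde x_i$ is $g_i$, such that:
\begin{itemize}
\item[a)] $\Om$ is equivariant for $G^n\rtimes S_n$;
\item[b)] its pull--back under gluing two points with inverse monodromies is the
contraction with $\eta^{-1}$ of the classes of the pieces;
\item[c)] inserting the invariant vector $1\in A_e$ is the pull--back under
forgetting an unramified point, and $\Om(v,w,1)=\eta(v,w)$ on the three--pointed
genus zero cover whose chosen points lie on one component.
\end{itemize}
We always take $n\geq1$, since c) determines the classes with $n=0$. The degree
zero part $\om$ of $\Om$ is equivalent to a $G$--Frobenius algebra structure on $A$
[JKK, Tu]. The classes $\psi_i$ will be those pulled back from $\M_{\gamma,n}$.

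\subsection{Operations}

\subsubsection{Change of group}
For $G'\subset G$, the stack $\M^{G'}_{\gamma,n}$ is open and closed in
$\M^G_{\gamma,n}$, so theories can be restricted to $G'$--covers. The restriction
to trivial covers is the \emph{untwisted sector}. It is a CohFT on $A_e$ on which
$G$ acts by automorphisms.

A surjection $s:\tilde G\to G$ gives by pull--back the \emph{inflation}
$\tilde\Om$. It is a $\tilde G$--CohFT with sectors $\tilde A_g=A_{s(g)}$.

A $G'$--CohFT $\Om'$ on $A'$ \emph{induces} a $G$--CohFT $\Ind_{G'}^G\Om'$ on
$\bigoplus_{y\in G/G'}yA'$. This is the equivariant system which equals $\Om'$ on
$G'$--covers with inputs in $A'$, and which vanishes on inputs $v_i\in y_iA'$
unless $P\times_G(G/G')$ has a section through all the points $(\tilde x_i,y_i)$.

\subsubsection{Discrete torsion}
The twisted group ring $k^\a[G]$ is a $G$--Frobenius algebra [K]. Multiplying $\Om$
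by its degree zero theory gives the \emph{twist} $\Om\otimes k^\a[G]$. Twisting by
$\a^{-1}$ undoes this. For an ordinary CohFT $\Lambda$ we write
$\Lambda\otimes k^\a[G]$ for the twist of its inflation to $G$.

\subsubsection{$R$--matrices}\label{Rmat}
An \emph{$R$--matrix} is a series $R=1+R_1z+\cdots$ of even $G$--equivariant
operators on $A$ that preserve the sectors, with $R(z)R^*(-z)=1$. Its restriction
to $A_e$ is denoted $R_e$.

We define $R.\Om$ by the unit--preserving graph sum of [PPZ, \S2], with all
push--forwards obtained by base change along $\M^G_{\gamma,n}\to\M_{\gamma,n}$.
This makes sense: on the preimage of a stratum, the contraction of the vertex
classes with the edge bivectors does not depend on choices of points over the
nodes, by a). Likewise the translation term is invariant, so it lives on the
pull--back of the universal curve. The proof in [PPZ] that this is a group action
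on theories with unit uses only the axioms and the intersection formulas for
strata and $\psi$--classes. These formulas are preserved by flat base change, so
the same holds here. The action commutes with restriction, inflation and twisting,
and it does not change $\om$.

Let $r$ be an even equivariant operator which preserves the sectors and satisfies
$r^*=(-1)^{l+1}r$, where $l\geq1$. We call such an $r$ \emph{symplectic}. Then
$\exp(-rz^l)$ does not change $\Om$ in degrees below $2l$. In degree $2l$ it adds a
system $\hat r\om$ that is linear in $r$ and depends only on $r$ and $\om$.

We need $\hat r\om$ explicitly in genus zero. Regard one marked point $\infty$ as
the output, and index the inputs by a set $J$. For $\emptyset\ne S\subset J$ put
$$
\tau_{\{i\}}=\psi_i^l,\qquad \tau_J=-(-\psi_\infty)^l,\qquad
\tau_S=-\xi_{S*}\sum_{a+b=l-1}\psi_\bullet^a(-\psi_\circ)^b\quad\text{otherwise}.
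$$
Here $\xi_S$ is the inclusion of the divisor $D_S$ on which $S$ bubbles off,
$\psi_\circ$ is taken at the node on the side of $S$, and $\psi_\bullet$ on the
other side. If $r1=0$, then
\begin{equation}\label{rhat}
\hat r\om(v_J)=\sum_S\tau_S\cdot\om\bigl(r\,\om(v_S),v_{J\setminus S}\bigr),
\end{equation}
where the coefficient is locally constant on the preimage of $D_S$. The classes
$\tau_S$ have the following standard properties.
\begin{itemize}
\item[(T1)] The restriction of $\tau_S$ to $D_S$ is
$\psi_\bullet^l-(-\psi_\circ)^l$. Any other $\tau_{S'}$ restricts to the
corresponding class on one of the two factors if $S,S'$ are nested or disjoint,
and to zero otherwise.
\item[(T2)] Under forgetting an input $j$, $\tau_S$ pulls back to
$\tau_S+\tau_{S\cup\{j\}}$.
\item[(T3)] $\int_{\M_{0,l+3}}\tau_S=(-1)^{|S|-1}$.
\end{itemize}

\subsubsection{Derivations}
A \emph{derivation} of $\om$ of degree $d>0$ is a system $\d$ of classes of degree
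$d$ such that $\om+\epsilon\d$ satisfies a)--c) over $k[\epsilon]/(\epsilon^2)$. The
systems $\hat r\om$ are derivations. If two $G$--CohFTs agree in degrees below $d$,
then their difference in degree $d$ is a derivation.

\subsection{Locally Galois algebras}
Let $\I$ be the $G$--set of primitive idempotents of $A_e$, and let $G_p$ be the
stabilizer of $p\in\I$. The idempotents are central in $A$. Twisted commutativity
gives $pA_g=p\varphi_g(p)A_g$, which is zero for $g\notin G_p$. So $A=\bigoplus_ppA$,
and $pA$ is a $G_p$--Frobenius algebra whose identity sector $pA_e$ is local.

We call $A$, and any $G$--CohFT on it, \emph{locally Galois} if $pA_g$ contains a
unit of $pA$ for all $p\in\I$ and $g\in G_p$. When $G$ fixes every $p$, this is the
Galois condition $A_gA_h=A_{gh}$ of [K].

\subsubsection{Lemma}\label{galois}
{\it $A$ is locally Galois if and only if $pA_g$ is a faithful $pA_e$--module for
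all $p$ and all $g\in G_p$. In this case $G_p$ acts trivially on $pA_e$, and
$pA\simeq pA_e\otimes k^{\a_p}[G_p]$ for a unique class $\a_p\in H^2(G_p,k^*)$, by an
isomorphism that is the identity on $pA_e$.}

\Pf A module that contains a unit is faithful. Conversely, the orthogonal
complement in $pA_e$ of the ideal $pA_g\cdot pA_{g^{-1}}$ is the annihilator of
$pA_g$. If the annihilator is zero, the ideal is the whole local ring. So some
product $u_gu'$ of elements of pure parity is invertible, and $u_g\in pA_g$ is a
unit. It is even, because an odd element of $A_g$ has square zero.

We have $pA_g=pA_eu_g$, and $\varphi_g$ acts on $pA$ as conjugation by $u_g$. Hence
$\varphi_g$ is trivial on $pA_e$. The products $u_gu_hu_{gh}^{-1}$ form a cocycle
with values in the even units of $pA_e$. This group is the product of $k^*$ and a
uniquely divisible group, so its second cohomology is $H^2(G_p,k^*)$. The action
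and the metric $\eta(a,b)=\eta(ab,1)$ are determined by the product. \qed

\subsection{Theorem}\label{main}
{\it Let $\Lambda$ be a CohFT with unit on a space $V$, and let $G$ act on it by
automorphisms. Assume that $G_p$ acts trivially on $pV$ for every primitive
idempotent $p\in\I$ of $V$.
\begin{itemize}
\item[1)] The locally Galois $G$--Frobenius algebras with identity sector $V$, up to
isomorphisms that fix $V$, are in bijection with the elements
$(\a_p)\in\prod_{p\in\I/G}H^2(G_p,k^*)$.
\item[2)] For each such algebra $A$, the $G$--CohFTs with algebra $A$ and untwisted
sector $\Lambda$ form a non--empty set. The $R$--matrices with $R_e=1$ act simply
transitively on it. Two members that agree in genus zero are equal.
\item[3)] There are CohFTs $\Lambda_p$ on $pV$ and a $G$--equivariant $R$--matrix
$R_\Lambda$ on $V$ with $\Lambda=R_\Lambda.\bigoplus_{p\in\I}\Lambda_p$, such that every
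theory in 2) is
\begin{equation}\label{normal}
\Om=R.\bigoplus_{p\in\I/G}\Ind_{G_p}^G\bigl(\Lambda_p\otimes k^{\a_p}[G_p]\bigr)
\end{equation}
for a unique $R$ with $R_e=R_\Lambda$.
\end{itemize}}

By Lemma \ref{galois} the assumption on $\Lambda$ is necessary, so the theorem
covers all locally Galois theories. The proof takes up the next three sections.

\section{The space of branched lifts}

In this section and the next, $G=N\rtimes H$, with projection $s:G\to H$.

\subsection{Lifts}
Let $B$ be a smooth connected projective variety. Let $C\to B$ be a projective
family of connected nodal curves, not necessarily stable, with $n\geq1$ disjoint
sections in the smooth locus. We call these the \emph{heavy} points. Let $Q\to C$
be an admissible $H$--cover.

A \emph{lift} over $b\in B$ with $j$ \emph{light} points consists of the following.
\begin{itemize}
\item[--] A stable map $C'\to C_b$ of degree one from a curve of the same genus,
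with $n$ heavy marked points over the sections and $j$ further, light, marked points.
\item[--] An admissible $G$--cover $P\to C'$ with monodromy in $N$ at the light points.
\item[--] An isomorphism with $Q_b$ of the cover of $C_b$ obtained by contracting $P/N$.
\end{itemize}
The maximal contracted subtrees of $C'$ are the \emph{bubbles}. Let $X_m$ be the
coarse moduli space of lifts with at most $m$ light points. It is finite over a
space of stable maps, hence projective. The cover $Q\times_HG$ defines a section
$\sigma:B\to X_0$.

Two lifts over the same $b$ are \emph{equivalent} if their covers are isomorphic,
compatibly with $Q_b$, outside a finite subset of $C_b$. This defines a relation
$\R_m\subset X_m\times X_m$, which is constructible because it is algebraic on each
pair of strata. It is also closed. Indeed, let two sequences of equivalent lifts
converge, and remove from the limit curve small neighbourhoods of the special
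points of both limits. The remaining compact surface, together with its two covers,
deforms to the nearby fibres. So the two limit covers are isomorphic on it, and the
limits are equivalent.

Thus $\R_m$ is a projective variety, and $Y_m=X_m/\R_m$ is a compact Hausdorff space
over $B$. There are closed embeddings $Y_m\subset Y_{m+1}$.

\subsection{Proposition}\label{acyclic}
{\it For all $m$ and $q$ there is an $m'\geq m$ such that the image of
$H^q(Y_{m'})\to H^q(Y_m)$ consists of classes pulled back from $B$.}

\Pf We first treat one closed connected surface $\Sigma$, with a finite subset $D$
and an $H$--cover $Q$ of $\Sigma\setminus D$. We put a cell structure on the set $W$
of isomorphism classes of lifts of $Q$ defined outside an unspecified finite set.

Take a triangulation with $D$ among its vertices. Its barycentric subdivision folds
onto a triangle, which we regard as a square by adding a vertex on one side. We get
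a map $f:\Sigma\to[0,1]^2$ that is a homeomorphism on each closed face and sends $D$
to the corners. Let $L$ and $L'$ be the preimages of an interior vertical line and
an interior horizontal line. Then $L\cap L'$ is a finite set.

Choose $0<x_1<\dots<x_a<1$ and $0<y_1<\dots<y_c<1$. Together with $0$ and $1$, these
coordinates define a finite grid of points in the square. The complement of its
preimage in $\Sigma$ retracts onto a graph. This graph is the union of $a+1$ parallel
copies of $L$ and $c+1$ parallel copies of $L'$, which run between the grid points.
A lift on this complement is therefore the same as lifts $P_0,\dots,P_a$ on $L$, lifts
$P'_0,\dots,P'_c$ on $L'$, and isomorphisms $P_i\simeq P'_j$ over $L\cap L'$ for all
$i,j$.

The sets $W_{a,c}$ of isomorphism classes of such data form a bisimplicial set. The
faces delete a line and the degeneracies repeat one. Merging two adjacent
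coordinates is a face map, and an element is degenerate exactly when some $x_i$ or
$y_j$ carries no branch point. Every lift has a unique smallest grid, so the points
of the geometric realization are the elements of $W$.

We claim that $W$ is rationally acyclic. Fix $P_0,\dots,P_a$. Let $U$ be the set of
isomorphism classes of lifts $P'$ on $L'$ with isomorphisms to all the $P_i$ over
$L\cap L'$. It is not empty: $s$ splits, and any two lifts over a finite set are
isomorphic. The part of $W_{a,\bullet}$ over $(P_i)$ is the quotient of the
contractible simplicial set $c\mapsto U^{c+1}$ by the finite group
$\prod_i\mathrm{Aut}(P_i)$. Hence it is rationally acyclic. Taking homology in the
direction $c$ therefore leaves the chains of $a\mapsto (U')^{a+1}$, where $U'$ is the
non--empty set of classes of lifts on $L$. This is again contractible, which proves
the claim.

Now fix $b\in B$. Let $W_b$ be the product of the complexes $W$ for the components
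of the normalization of $C_b$, where $D$ consists of the heavy points and the
preimages of nodes. As a set, $W_b$ is the union of the fibres $Y_{m,b}$. Indeed, if
the monodromies on the two branches of a node do not match, one inserts a bubble
with one light point there. Each $Y_{m,b}$ lies in a finite subcomplex of $W_b$, and
each finite subcomplex lies in some $Y_{m',b}$. The latter inclusion has closed graph,
by the argument used for $\R_m$, since a closed cell carries a continuous family of
covers. So it is a topological embedding.

Since $W_b$ is rationally acyclic, every finite subcomplex is contained in a larger
one in which its reduced homology dies. Hence there is an $m'$ for which
$\tilde H^*(Y_{m',b})\to\tilde H^*(Y_{m,b})$ is zero. It can be chosen independently
of $b$, because the pairs $(C_b,Q_b)$ have finitely many topological types.

Finally let $\mathcal C_m$ be the cone of $k_B\to Rf_{m*}k$, where $f_m:Y_m\to B$. By
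proper base change, $\mathcal C_{m'}\to\mathcal C_m$ is zero on cohomology sheaves. It
therefore raises the Leray filtration on $H^q(B,-)$, and a composite of $q+1$ such
maps is zero on $H^q(B,-)$. This is the assertion. \qed

\subsection{Descent}
For a projective variety $X$ put $h^q(X)=\mathrm{gr}^W_qH^q(X)$. We use three facts
from [D, \S\S5.3, 8.2, 8.3].
\begin{itemize}
\item[--] The weights of $H^q(X)$ are at most $q$.
\item[--] An element of $h^q(X)$ is the same as a rule which assigns a class in
$H^q(Z)$ to each map from a smooth projective $Z$ to $X$ and commutes with
pull--back. It suffices to give the rule after replacing $Z$ by alterations.
\item[--] For a continuous surjection $X\to Y$ of compact Hausdorff spaces, the
simplicial space of fibre powers $X^{(i)}=X\times_Y\dots\times_YX$ ($i+1$ factors)
computes $H^*(Y)$. If it is a simplicial variety, then $E_1^{i,q}=H^q(X^{(i)})$ is a
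spectral sequence of mixed Hodge structures.
\end{itemize}

A \emph{test family} is a map $\zeta:Z\to X_m$ with $Z$ smooth, connected and
projective. After an alteration, $Z$ carries a family of lifts and maps to the
product of the moduli spaces of the components of its generic fibre. We always make
such alterations. Two test families over $Z$ are \emph{equivalent} if they are so at
every point.

The \emph{core} of $\zeta$ is obtained by discarding the bubbles of the generic
fibre. We keep as light points only those smooth points of $C$, other than the heavy
ones, at which the cover ramifies. If the generic fibre of $C$ over $Z$ is nodal, we
regard the core as a collection of covers of the components of its normalization.
Equivalent families have the same core, up to numbering. If $C\to B$ is smooth, the
core is again a test family $\zeta^\flat$, equivalent to $\zeta$.

\subsubsection{Proposition}\label{descent}
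{\it
\begin{itemize}
\item[1)] Let $\Phi$ assign a class in $H^q(Z)$ to every test family, for all $m$,
compatibly with pull--back. If $\Phi$ agrees on equivalent families, then it is pulled
back from $B$.
\item[2)] Let $E$ assign a class in $H^q(Z)$ to every test family, for all $m$.
Suppose that the differences $E(\zeta)-E(\zeta')$ for equivalent $\zeta,\zeta'$ are
compatible with pull--back. Then for each $m$ there is a $\Phi\in h^q(X_m)$ such that
$\Phi-E$ agrees on equivalent families in $X_m$.
\end{itemize}}

\Pf The fibre powers of $X_m\to Y_m$ are projective varieties, because $\R_m$ is one.
Consider their spectral sequence. The differentials $d_j$ with $j\geq2$ that leave row
$q$ land in rows of weight less than $q$, and none of them enters the columns $i=0,1$.
So for $i=0,1$ the group $\mathrm{gr}^W_qE_\infty^{i,q}$ is the $i$--th cohomology of
$$
h^q(X_m)\to h^q(\R_m)\to h^q(X_m^{(2)})\to\cdots.
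$$

In 1), $\Phi$ is a $0$--cocycle for every $m'$, so it comes from $H^q(Y_{m'})$. Now
apply Proposition \ref{acyclic}.

In 2), the differences form a $1$--cocycle for every $m'$. Its class is represented
by an element of $H^{q+1}(Y_{m'})$ that vanishes on $X_{m'}$. For large $m'$, the
restriction of this element to $Y_m$ is pulled back from $B$. It vanishes along the
section $\sigma$, so it is zero. Hence the cocycle is a coboundary on $X_m$. \qed

\section{Derivations of an inflated theory}

Let $A$ be an $H$--Frobenius algebra, and let $\tilde\om$ be the inflation of its degree
zero theory to $G=N\rtimes H$. An operator $r$ on $\tilde A$ that preserves the sectors
is a family $r_g\in\End(A_{s(g)})$, $g\in G$.

\subsection{Theorem}\label{inflated}
{\it Let $\d$ be a derivation of $\tilde\om$ of degree $d>0$ that vanishes on
$H$--covers. If $d$ is odd, then $\d=0$. If $d=2l$, then $\d=\hat r\tilde\om$ for a
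symplectic $r$ with $r_h=0$ for all $h\in H$. If $N$ is abelian or $H$ is trivial, this
$r$ is unique and is determined by the genus zero part of $\d$.}

\smallskip
The theorem follows from the lemmas of this section. When $d$ is odd, all the
quantities $r$ and $\rho$ below are to be read as zero.

\subsection{Discs and cylinders}
At a light point with monodromy $u\in N$ we always insert the vector
$1\in A_e=\tilde A_u$, which is $G$--invariant. Since $N$ acts trivially on $\tilde A$,
the resulting classes only require chosen points of $P/N$ over the heavy points.

Let $T_m$ be the stack of $N$--covers of stable genus zero curves with one heavy point
$\infty$ and $m\geq2$ light points. Taking $\infty$ as the output, $\d$ gives the
\emph{disc terms} $\d^{\disc}\in H^d(T_m)\otimes A_e$.

For $h\in H$, let $T_m(h)$ be the stack of $G$--covers of stable genus zero curves with
heavy points $0,\infty$ and $m\geq1$ light points. Here the chosen points of $P/N$ are
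required to lie on one connected component and to have monodromies $h,h^{-1}$. Taking
$0$ as an input and $\infty$ as the output, we get the \emph{cylinder terms}
$\d^{\cyl}\in H^d(T_m(h))\otimes\End(A_h)$.

Both are unchanged by adding unramified light points, and they are understood to be
zero in the unstable cases. Since $\d$ is a derivation, their restriction to a boundary
divisor is the sum of the terms of the two sides. On $T_m(h)$ a side that contains only
light points contributes multiplication by its disc term.

For a set $S$ of inputs let $g_S$ be the monodromy that separates $S$ from the other
points. It is defined up to conjugation by $N$ on $T_m$, and by
$N\rtimes\langle h\rangle$ on $T_m(h)$. For a $G$--equivariant $\rho:N\to A_e$ and a
family $r$ that is invariant under conjugation by $N$, put
$$
\Delta(\rho)=\sum_S\tau_S\,\rho_{g_S},\qquad
\L(\rho)=\sum_{S\not\ni0}\tau_S\,\rho_{g_S},\qquad
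\K(r)=\sum_{S\ni0}\tau_S\,r_{g_S}.
$$
The first class lives on $T_m$, where invariance of $\rho$ under $N$ suffices to define
it. The other two live on $T_m(h)$, and in $\L(\rho)$ the vector $\rho_{g_S}$ acts on
$A_h$ by multiplication. By \eqref{rhat}, if $r$ is symplectic and $r_e=0$, the cylinder
terms of $\hat r\tilde\om$ are $\K(r)+\L(\rho)$ with $\rho_u=r_u1$.

\subsubsection{Lemma}\label{unique}
{\it Let $u\in N$.
\begin{itemize}
\item[1)] If $b\in A_e$ and $(\K(r)+\L(\rho))b=0$ on $T_{l+1}(e)$, then $r_ub=r_eb$.
\item[2)] If $N$ is abelian and $\K(r)=0$ on $T_{l+1}(h)$, then $r_{uh}=r_h$.
\end{itemize}}

\Pf In 1) put $h=e$, and in 2) let $b\in A_h$ be arbitrary. Consider covers with monodromy
$u$ at the $l+1$ light points and $u^jh$ at $0$. Take them with structure group
$\langle u\rangle$ in case 1) and $N\rtimes\langle h\rangle$ in case 2).

If $0\in S$, then $g_S$ is $N$--conjugate to $u^{j+|S|-1}h$. In case 2) one sees this by
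computing in the abelianization of the structure group. If $0\notin S$, then
$g_S=u^{|S|}$ in case 1). So the vanishing class is pulled back from $\M_{0,l+3}$, and
(T3) shows that
$$
\sum_{i=0}^{l+1}(-1)^i\binom{l+1}{i}\,r_{u^{j+i}h}\,b
$$
does not depend on $j$. Thus $j\mapsto r_{u^jh}b$ is a polynomial. It is periodic, hence
constant. \qed

\smallskip
This gives the uniqueness in Theorem \ref{inflated}. Suppose that $\hat r\tilde\om$
vanishes in genus zero and that $r_h=0$ for all $h\in H$. Then 1) gives $r_u=0$ for
$u\in N$. So the term $\L$ vanishes, and for abelian $N$ part 2) gives $r=0$.

\subsubsection{Localization}\label{loc}
We apply Section 2 to $\P^1$. In the disc case it has the heavy point $\infty$ and the
trivial $H$--cover. In the cylinder case it has the heavy points $0,\infty$ and the
$H$--cover with monodromies $h,h^{-1}$. Let $\C^*$ act on $\P^1$ through its $|G|$--th
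power, so that the action lifts to the cover, and let $z$ be the weight of $T_0\P^1$. We
take for $B$ a projective space of large dimension and for $C\to B$ the associated
$\P^1$--bundle. In the degrees that concern us, the cohomology of $X_m$ is then the
equivariant cohomology of the space of lifts on $\P^1$.

Let $F$ be the smooth variety of underlying stable maps with exactly $m$ light points. Its
fixed loci $F_S$ are indexed by the set $S\subset J$ of inputs that lie over $0$. In the
cylinder case, $S$ contains the heavy input. For $S\neq\emptyset$, stabilization identifies
$F_S$ with $D_S\subset\M_{0,|J|+1}$, or with the whole moduli space if $|S|=1$ or $S=J$. The
Euler class of the normal bundle is
$$
\varepsilon\,(z-\psi_\circ)(-z-\psi_\bullet),
$$
where $\varepsilon=z$ in the disc case and $\varepsilon=1$ in the cylinder case. If $|S|=1$,
the factor $z-\psi_\circ$ is absent and $\psi_\bullet$ is the class of that input. If $S=J$,
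the last factor is absent and $\psi_\circ=\psi_\infty$.

Write $T$ for $T_m$ or $T_m(h)$. The space of lifts maps onto the fibre product of $F$ and
$T$ over $\M_{0,|J|+1}$, with constant generic degree. So up to this constant, the
localization formula for the push--forward to $T$ is the base change of the one for
$F\to\M_{0,|J|+1}$.

Suppose now that $\beta$ is a system of classes of degree $d$ on these spaces $T$. Suppose
that $\Phi$ is an equivariant class on the space of lifts whose restriction over $F_S$ is
\begin{equation}\label{fixed}
\varepsilon\bigl(\beta(\text{bubble at }0)+c_{g_S}(-z)^l\bigr)
\end{equation}
for $S\ne\emptyset$, and zero for $S=\emptyset$. The push--forward of $\Phi$ to $T$ is a
polynomial in $z$, so the coefficients of $z^{-1}$ in the localization formula add up to
zero. The term $\beta$ contributes only for $S=J$, where it gives $\beta$. For the other
bubbles it is $O(z^{-2})$. Expanding the geometric series shows that $c_{g_S}(-z)^l$
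contributes $-\tau_Sc_{g_S}$. Therefore
\begin{equation}\label{residue}
\beta=\sum_S\tau_S\,c_{g_S}\qquad\text{on }T.
\end{equation}

\subsubsection{Lemma}\label{disc}
{\it There is a $G$--equivariant $\rho:N\to A_e$ with $\rho_e=0$ and
$\d^{\disc}=\Delta(\rho)$.}

\Pf Work in the disc case, and let $[0]\in H^2(C)$ be the class of the zero section. For a
test family $\zeta$ over $Z$ put
$$
E(\zeta)=\sum y^*[0]\cdot\d^{\disc}(\text{bubble})\in H^{d+2}(Z)\otimes A_e.
$$
The sum is over the bubbles of the generic fibre that are not attached at $\infty$, and
$y:Z\to C$ is the point of attachment.

Let $Z'\to Z$ be any map. The generic bubbles of $\zeta|_{Z'}$ arise by grafting those of
$\zeta$ onto those of $\zeta^\flat|_{Z'}$, and by adding unramified light points. Disc terms
are additive under grafting, and $y^*[0]$ vanishes on $Z'$ if the bubble has moved to
$\infty$. Hence
\begin{equation}\label{graft}
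E(\zeta|_{Z'})=E(\zeta)|_{Z'}+E(\zeta^\flat|_{Z'}).
\end{equation}
The last term is the same for equivalent families, so Proposition \ref{descent}.2 applies.
For any $m$ it gives a class $\Phi$ with $\Phi(\zeta)=E(\zeta)+\Phi(\zeta^\flat)$ on $X_m$.
After subtracting a class from $B$ we may assume that $\sigma^*\Phi=0$.

The core of a fixed locus is a cyclic cover branched at $0$ and $\infty$, with some
monodromy $u\in N$. On it $\Phi$ is a class of degree $d+2$ on $B$. We write this class as
$\rho_u\,z(-z)^l$. It depends only on the $N$--conjugacy class of $u$, and $\rho_e=0$. Since
$[0]$ restricts to $z$ along the zero section, $\Phi$ has the form \eqref{fixed}. By
\eqref{residue}, $\d^{\disc}=\Delta(\rho)$ on $T_j$ for all $j\leq m$.

As $m$ grows, the functions $\rho$ with these properties form a decreasing sequence of
non--empty affine subspaces of a finite dimensional space. So one $\rho$ works for all $m$.
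Averaging over $H$ makes it equivariant, and we may replace it by its even part. \qed

\subsubsection{Lemma}\label{cyl}
{\it There is a symplectic $r$ with $r_h=0$ for all $h\in H$ such that $\d$ and
$\hat r\tilde\om$ have the same cylinder terms.}

\Pf Put $\beta=\d^{\cyl}-\L(\rho)$. By (T1) and Lemma \ref{disc}, the disc contributions to
the boundary restrictions of the two summands cancel. So $\beta$ is additive on divisors
that separate $0$ from $\infty$. On any other boundary divisor it is the class $\beta$ of the
side containing $0$ and $\infty$. By (T2) and $\rho_e=0$, it is unchanged by adding
unramified light points.

Work in the cylinder case, and let $E(\zeta)$ be $\beta$ of the generic bubble at $0$, or zero
if there is none. The properties just listed give \eqref{graft} again. So we obtain $\Phi$ of
degree $d$, with $\sigma^*\Phi=0$ and $\Phi(\zeta)=E(\zeta)+\Phi(\zeta^\flat)$. The cores of the
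fixed loci are the cyclic covers with monodromy $g\in s^{-1}(h)$, taken up to conjugation by
$N$. On such a core write $\Phi=r_g(-z)^l$. Then $r_h=0$, and \eqref{residue} gives
\begin{equation}\label{KL}
\d^{\cyl}=\K(r)+\L(\rho).
\end{equation}
As before, we can take $r$ independent of $m$, equivariant and even.

Now exchange $0$ and $\infty$. Viewed as bilinear forms, $\d^{\cyl}$ and $\L(\rho)$ are
preserved, while $\K(r)$ becomes $\K((-1)^{l+1}r^*)$. So \eqref{KL} still holds for the
average of $r$ and $(-1)^{l+1}r^*$. This average is symplectic and vanishes on the sectors
of $H$. We call it $r$ again.

It remains to show that $r_u1=\rho_u$. For $h=e$ and the input $1$ at $0$, the cylinder term
is a disc term. It therefore equals $\Delta(\rho)=(\K(\rho)+\L(\rho))1$, where $\rho_u$ is also
viewed as a multiplication operator. So $\K(r-\rho)1=0$. Lemma \ref{unique}.1 now gives
$r_u1-\rho_u=r_e1-\rho_e=0$. \qed

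\subsection{Stable curves}

\subsubsection{Lemma}\label{stable}
{\it If $\d$ vanishes on $H$--covers and its cylinder terms vanish, then $\d=0$.}

\Pf The disc terms are special cylinder terms, so they vanish as well. Let $B$ be a smooth
projective variety mapping onto a component of $\M^H_{\gamma,n}$, let $(C,Q)$ be the
corresponding family, and fix inputs at the heavy points. Then $\d$ assigns a class to every
test family, compatibly with pull--back.

By the gluing axiom, this class is a sum over the components of the generic fibre. Each
summand is $\d$ of one component, contracted with $\tilde\om$ of the others. A component that
lies in a bubble contributes a disc or cylinder term, which is zero. Since $\tilde\om$ depends
only on the $H$--cover, the remaining summands see a bubble at a smooth unmarked point only as
a light point with input $1$. They do not see the bubbles at nodes and heavy points, nor the
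way $P$ is glued at the nodes over the given gluing of $Q$. By the unit axiom they do not see
unramified light points either.

So the class depends only on the core, and by Proposition \ref{descent}.1 it is pulled back
from $B$. It vanishes along $\sigma$, hence everywhere. In particular it vanishes on $X_0$. As
$B$ varies, the spaces $X_0$ cover $\M^G_{\gamma,n}/N^n$. Pull--back along a surjection from a
smooth projective variety is injective on cohomology, so $\d=0$. \qed

\smallskip
For $r$ as in Lemma \ref{cyl}, the derivation $\hat r\tilde\om$ vanishes on $H$--covers, because
$r_h=0$ for $h\in H$. Applying Lemma \ref{stable} to $\d-\hat r\tilde\om$ proves Theorem
\ref{inflated}.

\section{The classification}

\subsection{Idempotents}
Let $A$ be any $G$--Frobenius algebra. We separate its idempotents by viewing signs as
monodromies. For trivial $G$ this is a higher genus counterpart of the decomposition of
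$F$--manifolds [HM]. Here it only serves as a tool.

Let $M\subset A_e$ be the group of the elements $\sum_{p\in\I}\pm p$, and let
$\tilde G=M\rtimes G$. On the inflation $\tilde A$, let $\theta$ be multiplication by $\mu$ in the
sector $(\mu,g)$. Since $\mu$ and $\varphi_g(\mu)$ act in the same way on $A_g$, the map $\theta$
is an automorphism of the $\tilde G$--Frobenius algebra $\tilde A$. For any equivariant system of
classes $\d$ put
$$
D\d=\theta^*\tilde\d-\tilde\d .
$$
This vanishes on $G$--covers. For symplectic $r$, the system $D(\hat r\om)$ is the derivation of
$\tilde\om$ attached to the operator that equals $\mu r\mu-r$ in the sector $(\mu,g)$.

\subsubsection{Lemma}\label{support}
{\it Suppose that $D\d=0$, and let $v_i\in p_iA_{g_i}$. Then $\d(v_1,\dots,v_n)$ vanishes on a
component of $\M^G_{\gamma,n}$ unless the cover $P\times_G\I$ has a section through all the points
$(\tilde x_i,p_i)$. So $\d$ is determined by its restrictions $\d_p$ to $G_p$--covers with all
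inputs in $pA$.}

\Pf We may assume that $g_i$ fixes $p_i$. Take a smooth curve in the given component, and let
$\hat C$ be the unramified cover $P\times_G\I$ of the punctured curve. It has the punctures
$w_i=(\tilde x_i,p_i)$. Lifts of $P$ to $\tilde G$ are the same as double covers of $\hat C$. If a
lift has monodromies $(\mu_i,g_i)$, then $\mu_iv_i=\pm v_i$, where the sign is the monodromy of the
double cover at $w_i$.

Suppose that the component of $\hat C$ through $w_1$ has a puncture $w$ different from all the
$w_i$. There is a double cover ramified exactly at $w_1$ and $w$. For this lift, $D\d=0$ says that
$-\d(v_1,\dots,v_n)=\d(v_1,\dots,v_n)$. If there is no such $w$, then $w_1$ is the only puncture of
that component over the first marked point, and it is unramified. So the component has degree one,
and it passes through all the $w_i$. The last assertion follows by equivariance. \qed

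\subsubsection{Lemma}\label{split}
{\it Let $\d$ be an equivariant system of degree $d>0$ such that $D\d$ is a derivation of
$\tilde\om$. If $d$ is odd, then $D\d=0$. If $d$ is even, there is a canonical symplectic $r$ with
$D(\d-\hat r\om)=0$. If $\d$ vanishes on trivial covers, then $r_e=0$.}

\Pf By Theorem \ref{inflated}, $D\d$ is zero for odd $d$. For even $d$ it is the derivation attached
to a unique symplectic operator on $\tilde A$ that vanishes in the sectors $(1,g)$. Let
$c_\mu\in\End(A)$ be the sum of its components in the sectors $(\mu,g)$, $g\in G$.

Inflate further to $(M\times M)\rtimes G$, and let $\theta_1,\theta_2$ be the automorphisms coming
from the two copies of $M$. In the identity
$$
(\theta_1\theta_2)^*\d-\d=\theta_2^*(\theta_1^*\d-\d)+(\theta_2^*\d-\d),
$$
the three differences are the inflations of $D\d$ along the product map and the two projections. So
uniqueness gives
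$$
c_{\mu\nu}=\nu c_\mu\nu+c_\nu .
$$
Put $r=-|M|^{-1}\sum_\mu c_\mu$, which is symplectic. Averaging the last equation over $\mu$ gives
$c_\nu=\nu r\nu-r$. This means that $D\d=D(\hat r\om)$.

If $\d$ vanishes on trivial covers, then $D\d$ vanishes on $M$--covers. Uniqueness for the group $M$
shows that all $c_\mu$ vanish on $A_e$. \qed

\subsection{Proposition}\label{linear}
{\it Let $A$ be locally Galois, and let $\d$ be a derivation of $\om$ of degree $d>0$ that vanishes
on trivial covers. If $d$ is odd, then $\d=0$. If $d$ is even, then $\d=\hat r\om$ for a unique
symplectic $r$ with $r_e=0$, and $r$ is determined by the genus zero part of $\d$.}

\Pf By Lemma \ref{split} we may assume that $D\d=0$. Then $\d_p$ is a derivation of the
$G_p$--Frobenius algebra $pA$. Indeed, by Lemma \ref{support} the other idempotents contribute
neither to the contraction at a non--separating node nor to an insertion of $1$.

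Twist by $\a_p^{-1}$. By Lemma \ref{galois}, this turns $pA$ into the inflation of $pA_e$ from the
trivial group. Theorem \ref{inflated} with $N=G_p$ and $H$ trivial shows that $\d_p$ is attached to a
unique symplectic operator on $pA$ that vanishes on $pA_e$. For odd $d$ it shows that $\d_p=0$. By
uniqueness, the sum $r$ of these operators is $G$--equivariant. It commutes with $M$. So
$\d-\hat r\om$ is killed by $D$ and has zero restrictions, and it vanishes by Lemma \ref{support}.

Suppose that $\hat r\om=0$ in genus zero and that $r_e=0$. Apply the uniqueness in Theorem
\ref{inflated} to $D(\hat r\om)$. It gives $\mu r\mu=r$, so $r$ preserves each $pA$. A second
application, to the twist of $pA$, gives $r=0$. \qed

\subsection{Proof of Theorem \ref{main}}
We begin with existence, and first work with the trivial group. In degree zero $D\Lambda=0$. Suppose
that $D\Lambda$ vanishes in degrees below $d$. Its part of degree $d$ is then a derivation, being the
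first difference of the two $M$--CohFTs $\theta^*\tilde\Lambda$ and $\tilde\Lambda$. By Lemma \ref{split},
this part either is zero or is removed by acting on $\Lambda$ with some $\exp(rz^{d/2})$. The operator
$r$ is canonical, so it commutes with $G$.

The product of these $R$--matrices converges $z$--adically. We obtain $\Lambda=R_\Lambda.\Lambda'$, where
$R_\Lambda$ and $\Lambda'$ are $G$--equivariant and $D\Lambda'=0$. By Lemma \ref{support}, $\Lambda'$ is a
direct sum of CohFTs $\Lambda_p$ on the spaces $pV$.

Given the classes $\a_p$, the direct sum in \eqref{normal} is a locally Galois $G$--CohFT with untwisted
sector $\Lambda'$. Act on it by the $R$--matrix that is $R_\Lambda$ on $V$ and $1$ on the twisted sectors.
The result has untwisted sector $\Lambda$. So all $(\a_p)$ occur and the set in 2) is non--empty. Since
$A$ is determined by the algebras $pA$ for $p\in\I/G$, Lemma \ref{galois} completes the proof of 1).

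Now let $\Om$ and $\Om'$ have the same algebra and the same untwisted sector. Suppose that they agree in
degrees below $d$. Their difference in degree $d$ is a derivation that vanishes on trivial covers. By
Proposition \ref{linear} it is zero or equal to $\hat r\om$ with $r_e=0$. Acting on $\Om'$ by
$\exp(-rz^{d/2})$ makes the theories agree up to degree $d$ and does not change the untwisted sector. The
product of these corrections is an $R$--matrix with $R_e=1$ and $\Om=R.\Om'$.

Finally suppose that $R=1-rz^l+\cdots$, with $R_e=1$, fixes the genus zero part of a theory. Then
$\hat r\om=0$ in genus zero, and so $r=0$. Hence $R=1$. This proves that the action is free and that genus
zero determines the theory. Part 3) follows from 2) and the construction above. \qed

\section{Semisimple theories and global quotients}

\subsection{Part I: Semisimple theories}
Teleman's theorem [Te], in the form of [Pa, Theorem 7], states that a CohFT with unit whose Frobenius
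algebra is semisimple equals $R.\om$ for a unique $R$--matrix.

\subsubsection{Theorem}\label{semisimple}
{\it Let $\Om$ be a $G$--CohFT whose identity sector $A_e$ is semisimple. Then $\Om=R.\om$ for a unique
$R$--matrix. Its algebra is locally Galois. It is given by a finite $G$--set $\I$, an invariant function
$p\mapsto\eta(p,p)\in k^*$ and classes $\a_p\in H^2(G_p,k^*)$ for $p\in\I/G$.}

\Pf We have $pA_e=kp$. For $g\in G_p$, the trace axiom gives
$$
\mathrm{STr}(p|_{A_g})=\mathrm{STr}(\varphi_{g^{-1}}\,p|_{A_e})=1 .
$$
So $pA_g$ is non--zero, and hence faithful over $kp$. By Lemma \ref{galois}, $A$ is locally Galois and has
the stated form, in agreement with [Tu].

Write the untwisted sector as $R_e.\om_e$. By uniqueness, $R_e$ is $G$--equivariant. Extend it by $1$ on the
twisted sectors and apply it to $\om$. The result has the same algebra and the same untwisted sector as
$\Om$. Now apply Theorem \ref{main}.2. \qed

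\smallskip
In particular, all classes of such a theory are combinations of boundary strata of $\M^G_{\gamma,n}$
decorated with $\kappa$-- and $\psi$--classes.

\subsection{Part II: Gromov--Witten theory}
Let $G$ act on a smooth projective variety $X$ with an invariant ample class $L$, and let $k$ be the field
of complex Puiseux series in $t$. Consider the equivariant stable maps $f:P\to X$ from pointed admissible
covers, with weight $t^{L\cdot\beta}$, where $\beta=f_*[P]/|G|$. Their virtual classes define a $G$--CohFT
$\Om^{X,G}$ on $A=\bigoplus_gH^*(X^g)$ [JKK, P]. It is compatible with restriction to subgroups, and its
untwisted sector is the Gromov--Witten CohFT $\Lambda^X$ of $X$. The Gromov--Witten theory of $[X/G]$ is
obtained by restricting to invariant inputs and pushing forward to $\M_{\gamma,n}$. Its quantum cohomology
ring is $A^G$.

If $QH(X)$ is semisimple, Theorem \ref{semisimple} applies to every action on $X$. It also applies to the
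action of $S_n$ on $X^n$. The next result has no such hypothesis.

\subsubsection{Theorem}\label{gw}
{\it Let $\Gamma$ be a connected linear algebraic group acting on a smooth projective variety $X$, and let
$G\subset\Gamma$ be a finite subgroup. Then every sector of $\Om^{X,G}$ contains a unit. Consequently there
is a class $\a_p\in H^2(G,k^*)$ for each primitive idempotent $p$ of $QH(X)$ such that
$$
QH([X/G])\simeq\bigoplus_p\,pQH(X)\otimes Z(k^{\a_p}[G]),
$$
where $Z$ denotes the centre, and in all genera
$$
\Lambda^X=R_e.\bigoplus_p\Lambda_p,\qquad
\Om^{X,G}=R.\bigoplus_p\Lambda_p\otimes k^{\a_p}[G].
$$
The theory $\Om^{X,G}$ is determined by $\Lambda^X$ and by its own genus zero part.}

\Pf The group $G$ acts trivially on $H^*(X)$. By Lemma \ref{galois} and Theorem \ref{main}, it suffices to
show that each $A_g$ is a faithful $QH(X)$--module. This only involves the cyclic group generated by $g$. Let
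$\ell\geq2$ be its order. The element $g$ is semisimple, so it lies in a torus of $\Gamma$. Hence
$g=\lambda(\varsigma)$ for a cocharacter $\lambda:\C^*\to\Gamma$ and a primitive $\ell$--th root of unity
$\varsigma$.

Let $\mathcal E\to\P^1$ be the $X$--bundle $(X\times(\C^2\setminus0))/\C^*$, where $w\in\C^*$ acts by
$(\lambda(w)x,wa,wb)$. Let $\varsigma$ act on $\mathcal E$ by $(x,a,b)\mapsto(x,a,\varsigma^{-1}b)$. This action
rotates the base. It is trivial on the fibre $b=0$ and is given by $g$ on the fibre $a=0$. So the
$\varsigma$--sector of the equivariant theory of $\mathcal E$ is
$$
V_0\oplus V_1=H^*(X)\oplus H^*(X^g).
$$
It is a module over $QH(\mathcal E)$. Extend $L$ to $\mathcal E$, let $y$ be the class of a fibre, and record
$y\cdot\beta$ by a further variable $q$. We make three observations.

First, $H^*(\mathcal E)\to H^*(X)$ is onto. At $q=0$, a class $c\in H^*(\mathcal E)$ acts on $V_0=A_e$ and on
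$V_1=A_g$ through the quantum action of $c|_X$. Indeed, the covers $P$ involved are connected of genus zero, and
at $q=0$ they map into one of the two invariant fibres. The normal bundle of such a fibre is a non--trivial
character, so it contributes neither invariant deformations nor obstructions.

Second, the degree modulo $\ell$ of the equivariant line bundle $f^*\mathcal O(1)$ is determined by its weights at
the two ramified marked points. So the diagonal blocks of any $c\star$ involve only integral powers of $q$. The two
off--diagonal blocks involve exponents in $\kappa+\mathbb Z$ and in $1-\kappa+\mathbb Z$ respectively, where $\kappa$
is $1/\ell$ or $1-1/\ell$. As $y|_X=0$, we get
$$
y\star=\begin{pmatrix}O(q)&q^{1-\kappa}(\Psi'+O(q))\\ q^{\kappa}(\Psi+O(q))&O(q)\end{pmatrix}
$$
with maps $\Psi:V_0\to V_1$ and $\Psi':V_1\to V_0$.

Third, the divisor axiom gives $y\star y=q\,\mathsf s+O(q^2)$ in $QH(\mathcal E)$. The pairing of $\mathsf s|_X$ with
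$v\in H^*(X)$ is the generating series of the one--point genus zero invariants of $\mathcal E$ in section classes, with
$v$ inserted in a fibre. So up to a power of $t$, $\mathsf s|_X$ is the Seidel element of the action. This element is
invertible in $QH(X)$, see [S] and, in the algebraic setting, [I, \S3].

The coefficient of $q^\kappa$ in the lower left block of $[y\star,c\star]=0$ shows that $\Psi:A_e\to A_g$ is
$QH(X)$--linear. The coefficient of $q$ in the upper left block of $(y\star)^2=(y\star y)\star$ shows that $\Psi'\Psi$
is multiplication by $\mathsf s|_X$. So $\Psi$ is injective, and $A_g$ is faithful. \qed

\subsubsection{Corollary}
{\it In the situation of Theorem \ref{gw}, let $G^*\to G$ be a Schur representation group. Then
$\Om^{X,G^*}=R.(\Lambda^X\otimes k[G^*])$ for a unique $R$--matrix with $R_e=1$.}

\Pf The theory $\Om^{X,G^*}$ is the inflation of $\Om^{X,G}$, and every $\a_p$ becomes trivial on $G^*$. Apply
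Theorem \ref{main}.2. \qed

\smallskip
This is the counterpart in Gromov--Witten theory of the lifting theorem for representation groups in [K].

\subsubsection{Examples}
Let $G\subset GL(W)$, and let $X=\P((W\otimes\mathcal V)\oplus\mathcal V')$ for vector bundles $\mathcal V,\mathcal V'$
on any smooth projective variety. Theorem \ref{gw} applies to $X$, although $QH(X)$ is in general not semisimple. It
never is if the base has odd cohomology.

The classes $\a_p$ can be non--trivial, and can depend on $p$, although no discrete torsion was put into the definition
of $\Om^{X,G}$. Let $G=(\mathbb Z/2)^2\subset PGL_2$ act on $\P^1$. The ring $QH(\P^1)$ has two primitive idempotents,
and the orbifold cohomology of $[\P^1/G]$ has dimension $5$. The centre of $k^\a[G]$ has dimension $4$ for trivial $\a$
and dimension $1$ otherwise. So exactly one of the two classes $\a_p$ is non--trivial.

\end{document}
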